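\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,mathtools,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{criterion}{Criterion}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}

\title{\bfseries Superharmonicity of nonlocal ground states: Concavity on intervals and the Brascamp--Lieb question for the fractional Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Dirichlet ground state $\ph$ of $(-\Delta)^{\alpha/2}$ is superharmonic on every bounded open subset of $\R^d$, for all $d\ge1$ and $0<\alpha<2$. More precisely, $-\Delta\ph>\lambda^{2/\alpha}\ph$, where $\lambda$ is the principal eigenvalue. For $d=1$ this settles the concavity conjecture of Ba\~nuelos, Kulczycki and M\'endez-Hern\'andez (Potential Anal., 2006). The proof applies Kaluza's lemma for Laplace transforms to a divided difference of the symbol. It covers $f(-\Delta)$ for every unbounded Bernstein function $f$ with a log-convex L\'evy density. We also answer the question of the same authors whether the fractional ground state of a convex domain is log-concave. It is log-concave on balls in all dimensions, but not on long double cones, for any $d\ge2$ and $0<\alpha<2$. If $d\ge3$ or $\alpha>1$, the ground state of a long double cone even has a nonconvex superlevel set.
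\end{abstract}

\noindent{\small\textbf{Keywords.} Fractional Laplacian; ground state; superharmonicity; log-concavity; Bernstein function; Kaluza's lemma.\par}
\smallskip
\noindent{\small\textbf{2020 Mathematics Subject Classification.} Primary 35R11, 60G52; Secondary 35P15, 44A10, 26B25.\par}

\section{Introduction}

A positive function on a convex set is called log-concave if its logarithm is concave, and quasi-concave if its superlevel sets are convex. The first property implies the second. The positive Dirichlet eigenfunction of the Laplacian, or ground state, is superharmonic by its very equation, and so it is concave on an interval. Its shape in higher dimensions is described by a classical theorem.

\begin{theorem}[Brascamp and Lieb \cite{BL}]\label{thm:BL}
The ground state of the Laplacian on a bounded convex domain is log-concave.
\end{theorem}

For the fractional Laplacian $(-\Delta)^{\alpha/2}$, $0<\alpha<2$, with zero exterior condition, the eigenvalue equation gives no direct information on second derivatives. In 2004, Ba\~nuelos and Kulczycki \cite{BK} treated $\alpha=1$ through a Steklov problem, and obtained superharmonicity and hence concavity on an interval. In 2006, Ba\~nuelos, Kulczycki and M\'endez-Hern\'andez \cite{BKM} proved for every $\alpha$ that the ground state of $(-1,1)$ is concave on $(-\frac12,\frac12)$. They conjectured that it is concave on the whole interval, and they asked whether Theorem~\ref{thm:BL} holds for $0<\alpha<2$. In 2015, Ba\~nuelos and DeBlassie \cite{BD} proved superharmonicity on Lipschitz domains when $2/\alpha$ is an integer; they credit the case of the ball to Ka{\ss}mann and Silvestre. More recently, Abatangelo and Jarohs \cite{AJ} obtained superharmonicity for $1<\alpha<2$ in balls of dimension up to $11$, with a computer-assisted step. For the related equation $(-\Delta)^{1/2}u=1$, Kulczycki \cite{Kul} proved concavity on convex planar domains. These are the strongest earlier results known to us, although we cannot exclude overlap with very recent preprints.

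Each of these results restricts the exponent, the domain or the part of the domain considered. Which property of the operator makes its ground state superharmonic? We show that log-convexity of a single density suffices. Throughout the paper,
\begin{equation}\label{eq:f}
f(s)=bs+\int_0^\infty(1-e^{-st})\,m(t)\,dt,\qquad b\ge0,\quad m>0,\quad \int_0^\infty(1\wedge t)\,m(t)\,dt<\infty,
\end{equation}
and $f$ is assumed to be unbounded. The ground state of $f(-\Delta)$ with zero exterior condition is defined in Section~\ref{sec:main}.

\begin{maintheorem}[Superharmonicity of ground states]
Let $m$ be log-convex and let $D\subset\R^d$ be a nonempty bounded open set. Let $\ph$ be the ground state of $f(-\Delta)$ on $D$, with eigenvalue $\lambda$, and put $\Lambda=f^{-1}(\lambda)$. Then $\ph\in C^\infty(D)$ and
\[
-\Delta\ph>\Lambda\ph>0\qquad\text{in }D.
\]
\end{maintheorem}

The extension from completely monotone to log-convex $m$ draws on the work of Mao and Tian \cite{MT} on complete monotonicity (CM) of ratios of Laplace transforms. Their proof combines two facts. The first is the continuous form of Kaluza's lemma: the reciprocal of the Laplace transform of a log-convex function is a Bernstein function. The second is that a divided difference of a Bernstein function is the Laplace transform of a discounted tail of its L\'evy measure. We use these facts in the opposite order, and find that
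\begin{equation}\label{eq:g}
g(s)=\frac{s-\Lambda}{f(s)-f(\Lambda)}
\end{equation}
is a Bernstein function. Now $-\Delta-\Lambda=g(-\Delta)\bigl(f(-\Delta)-\lambda\bigr)$. The right-hand factor sends $\ph$ to a negative measure outside $D$, and $g(-\Delta)$ sends such a measure to a positive function inside $D$. When $m$ is CM, it is known that \eqref{eq:g} is a complete Bernstein function. That fact is central to Kwa\'snicki's spectral theory on the half-line \cite{Kw}.

The Main Theorem leads to two criteria for the shape of $\ph$.

\begin{criterion}[Concavity]\label{crit:conc}
If $m$ is log-convex and $D$ is a bounded interval, then $\ph$ is strictly concave on $D$.
\end{criterion}

\begin{criterion}[Log-concavity]\label{crit:ball}
If $m$ is CM and $D$ is a ball in $\R^d$, then $\nabla^2\log\ph\le-(\Lambda/d)\,\mathrm{Id}$ in $D$.
\end{criterion}

Our principal application is $f(s)=s^{\alpha/2}$. Criterion~\ref{crit:conc} then proves the conjecture of \cite{BKM}, and Criterion~\ref{crit:ball} answers their question affirmatively for balls. For general convex domains the answer is negative. Consider the double cone
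\[
D_L=\{(x,y)\in\R\times\R^{d-1}:\ |x|/L+|y|<1\},
\]
which is a rhombus when $d=2$.

\begin{theorem}\label{thm:counter}
Let $d\ge2$ and $0<\alpha<2$, and let $L$ be sufficiently large. Then the ground state of $(-\Delta)^{\alpha/2}$ on $D_L$
\begin{itemize}
\item[\textup{(i)}] is not log-concave;
\item[\textup{(ii)}] is not quasi-concave, provided that $d+\alpha>3$.
\end{itemize}
\end{theorem}

Section~2 contains the proofs of the Main Theorem and the criteria, and Section~3 specializes them to the fractional Laplacian. Theorem~\ref{thm:counter} is proved in Section~4. Section~5 lists other operators and the cases left open.

\section{Main theorem and criteria}\label{sec:main}

A Bernstein function is a smooth nonnegative function on $(0,\infty)$ whose derivative is CM. These are exactly the functions
\begin{equation}\label{eq:LK}
g(s)=g_0+g_1s+\int_{(0,\infty)}(1-e^{-st})\,\kappa(dt),\qquad g_0,g_1\ge0,\quad\int(1\wedge t)\,\kappa(dt)<\infty,
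\end{equation}
with $\kappa\ge0$, and the class is closed under finite pointwise limits \cite[Ch.~3]{SSV}. We write $\cL$ for the Laplace transform. If $b\ge0$ and $\Theta\ne0$ is CM and integrable near $0$, then $b+\cL\Theta$ is a Stieltjes function. Its reciprocal is therefore of the form \eqref{eq:LK} with $\kappa$ having a CM density \cite[Thm.~7.3]{SSV}.

The next lemma is the continuous form of Kaluza's theorem \cite{Kal}; see Hirsch \cite{Hir} and \cite[Lemma~2.1]{MT}. We include the usual short proof.

\begin{lemma}\label{lem:kaluza}
Let $b\ge0$, and let $\Theta>0$ be nonincreasing and log-convex on $(0,\infty)$ and integrable near $0$. Then $1/(b+\cL\Theta)$ is a Bernstein function.
\end{lemma}

\begin{proof}
Suppose first that $b=0$ and $\Theta(0):=\Theta(0^+)<\infty$. For $h>0$ put $a_n=\Theta(nh)/\Theta(0)$, and define $c_n$ by $a_n=\sum_{k=1}^nc_ka_{n-k}$ for $n\ge1$. Then $c_1=a_1>0$ and
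\[
a_nc_{n+1}=\sum_{k=1}^nc_k\,(a_{n+1}a_{n-k}-a_na_{n+1-k}).
\]
Each bracket is nonnegative by log-convexity, so $0\le c_n\le a_n\le1$ by induction. Hence
\[
\Bigl(h\sum_{n\ge0}\Theta(nh)e^{-nhs}\Bigr)^{-1}=\frac{1-\sum_{n\ge1}c_ne^{-nhs}}{h\,\Theta(0)}
\]
is a Bernstein function of $s$. It tends to $1/\cL\Theta(s)$ as $h\downarrow0$.

In general, apply this case to $\Theta(t+1/j)+bje^{-jt}$. This function is bounded, nonincreasing and log-convex, and its Laplace transform tends to $b+\cL\Theta$ as $j\to\infty$.
\end{proof}

We now fix the setting. Let $\hat u(\xi)=\int e^{-i\xi\cdot x}u(x)\,dx$ and $h_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$, and put $\nu=\int_0^\infty h_t\,m(t)\,dt>0$. For real functions define
\begin{align*}
\cE(u,v)&=(2\pi)^{-d}\int f(|\xi|^2)\,\hat u\,\overline{\hat v}\,d\xi\\
&=b\int\nabla u\cdot\nabla v+\frac12\iint\bigl(u(x)-u(x')\bigr)\bigl(v(x)-v(x')\bigr)\nu(x-x')\,dx\,dx'.
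\end{align*}
Let $H=\{u\in L^2(\R^d):\cE(u,u)<\infty\}$, and let $H_0(D)$ be the closure of $C_c^\infty(D)$ in $H$. By mollification, $H_0(D)$ contains every $u\in H$ with compact support in $D$.

Since $f$ is unbounded, $H_0(D)$ embeds compactly in $L^2$. Thus $\cE(u,u)/\|u\|_2^2$ attains its minimum $\lambda>0$ on $H_0(D)\setminus\{0\}$. A minimizer cannot change sign, since otherwise $|u|$ would have smaller energy. The minimizers therefore span a line, and the \emph{ground state} $\ph\ge0$ is a generator of this line. It vanishes outside $D$, has all the symmetries of $D$, and satisfies
\begin{equation}\label{eq:weak}
\cE(\ph,\eta)=\lambda\langle\ph,\eta\rangle,\qquad\eta\in H_0(D).
\end{equation}
Let $X_t$ be the L\'evy process with semigroup $P_t=e^{-tf(-\Delta)}$, and let $\tau$ be its exit time from $D$. The form $(\cE,H_0(D))$ is that of the process killed at time $\tau$ \cite[\S4.4]{FOT}. Hence, for almost every $x$,
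\begin{equation}\label{eq:killed}
\ph(x)=e^{\lambda t}\,\mathbb E_x[\ph(X_t);\,t<\tau]\le e^{\lambda t}P_t\ph(x).
\end{equation}

\subsection{Proof of the main theorem}

We first describe how the eigenvalue equation fails outside $D$. No regularity of $\partial D$ is needed.

\begin{lemma}\label{lem:psi}
We have
\begin{equation}\label{eq:sub}
\cE(\ph,\eta)\le\lambda\langle\ph,\eta\rangle\qquad\text{for all }\eta\in H,\ \eta\ge0.
\end{equation}
Moreover, there is a finite positive measure $\psi\ne0$ on $\R^d\setminus D$ such that
\begin{equation}\label{eq:psi}
\hat\psi(\xi)=\bigl(\lambda-f(|\xi|^2)\bigr)\hat\ph(\xi).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:killed}, $\langle\ph-P_t\ph,\eta\rangle\le(1-e^{-\lambda t})\langle\ph,\eta\rangle$. Dividing by $t$ and letting $t\downarrow0$ gives \eqref{eq:sub}.

Since $\ph\in L^1$, the right-hand side of \eqref{eq:psi} is continuous and of polynomial growth. It defines a tempered distribution $\psi$, and $\langle\psi,\eta\rangle=\lambda\langle\ph,\eta\rangle-\cE(\ph,\eta)$ for Schwartz functions $\eta$. By \eqref{eq:sub}, $\psi$ is a positive measure. By \eqref{eq:weak}, it vanishes on $D$. Finally, take $\eta(x)=e^{-\eps|x|^2}$ and let $\eps\downarrow0$. The Gaussian probability density $(2\pi)^{-d}\hat\eta$ concentrates at the origin, so \eqref{eq:psi} and monotone convergence give $\psi(\R^d)=\lambda\int\ph\in(0,\infty)$.
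\end{proof}

Log-convexity enters only through the following lemma.

\begin{lemma}\label{lem:key}
Let $m$ be log-convex and $\Lambda>0$. Then the function $g$ in \eqref{eq:g}, extended continuously at $s=\Lambda$, has the form \eqref{eq:LK} with $\kappa\ne0$. If $m$ is CM, then $\kappa$ has a CM density.
\end{lemma}

\begin{proof}
As in the proof of \cite[Lemma~2.3]{MT}, consider the discounted tail
\[
\Theta(u)=\int_u^\infty e^{-\Lambda(t-u)}m(t)\,dt=\int_0^\infty e^{-\Lambda t}\,m(u+t)\,dt.
\]
It is integrable near $0$ by \eqref{eq:f}. By Tonelli's theorem,
\[
b+\cL\Theta(s)=b+\int_0^\infty\frac{e^{-\Lambda t}-e^{-st}}{s-\Lambda}\,m(t)\,dt=\frac{f(s)-f(\Lambda)}{s-\Lambda}=\frac1{g(s)}.
\]
The function $m$ is convex and integrable at infinity, so it is nonincreasing. Hence $\Theta$ is nonincreasing, and it is log-convex by H\"older's inequality. Lemma~\ref{lem:kaluza} shows that $g$ is a Bernstein function.

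If $\kappa=0$, then $f(s)=f(\Lambda)+(s-\Lambda)/(g_0+g_1s)$ is either bounded or affine. Both cases are excluded by our assumptions. If $m$ is CM, so is $\Theta$, and the last assertion follows from the fact recalled after \eqref{eq:LK}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The function $f$ increases continuously from $0$ to $\infty$, so $\Lambda=f^{-1}(\lambda)>0$ is well defined. Take $g$ and $\kappa$ from Lemma~\ref{lem:key}, and put
\begin{equation}\label{eq:JF}
J(x)=\int_{(0,\infty)}h_t(x)\,\kappa(dt),\qquad F(x)=\int J(x-x')\,\psi(dx').
\end{equation}
On $\{|x|\ge r\}$, where $r>0$, the kernel $h_t(x)$ and each of its $x$-derivatives are bounded by a constant times $1\wedge t$. Thus $J$ is positive and smooth there, and it is bounded together with each derivative. By Lemma~\ref{lem:psi}, $F$ is smooth and strictly positive in $D$.

Let $\eta\in C_c^\infty(D)$. The function $g(|\xi|^2)\hat\eta(\xi)$ is integrable. By Fubini's theorem its inverse Fourier transform is, at every point,
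\[
g(-\Delta)\eta=g_0\eta-g_1\Delta\eta+\int(\eta-h_t*\eta)\,\kappa(dt).
\]
On $\R^d\setminus D$ both $\eta$ and $\Delta\eta$ vanish, so there $g(-\Delta)\eta=-J*\eta$. By \eqref{eq:g} and \eqref{eq:psi},
\[
(|\xi|^2-\Lambda)\,\hat\ph=-g(|\xi|^2)\,\hat\psi.
\]
Since $\psi$ is carried by $\R^d\setminus D$, Parseval's formula gives
\[
\int\ph\,(-\Delta-\Lambda)\eta\,dx=-\int g(-\Delta)\eta\,d\psi=\int J*\eta\,d\psi=\int F\eta\,dx.
\]
In other words,
\begin{equation}\label{eq:identity}
-\Delta\ph=\Lambda\ph+F\qquad\text{in }D
\end{equation}
in the sense of distributions. By elliptic regularity, $\ph$ has a smooth version in $D$, which we use from now on. Then \eqref{eq:identity} holds pointwise, and $-\Delta\ph>\Lambda\ph\ge0$. A zero of $\ph$ in $D$ would be a local minimum with $\Delta\ph<0$, which is impossible. Hence $\ph>0$ in $D$.
\end{proof}

\subsection{Proofs of the criteria}

\begin{proof}[Proof of Criterion~\ref{crit:conc}]
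For $d=1$ the Main Theorem reads $\ph''<-\Lambda\ph<0$.
\end{proof}

\begin{proof}[Proof of Criterion~\ref{crit:ball}]
Let $D=\{|x|<R\}$. Then $\ph$ is radial, and so is $F$ by \eqref{eq:identity}. By Lemma~\ref{lem:key}, $\kappa(dt)=k(t)\,dt$ with $k$ CM. In particular $k'\le0$, and $k(t)=O(t^{-2})$ as $t\downarrow0$. For $x\neq0$, integration by parts gives
\[
\Delta J(x)=\int_0^\infty\partial_th_t(x)\,k(t)\,dt=-\int_0^\infty h_t(x)\,k'(t)\,dt\ge0.
\]
Thus $F$ is subharmonic in $D$, and so it is a nondecreasing function of $r=|x|$.

Put $v=-\ph'(r)/\ph(r)$ and $Q=\Lambda+F/\ph$. Equation \eqref{eq:identity} becomes $(r^{d-1}v)'=r^{d-1}(Q+v^2)$ with $v(0)=0$. Hence
\begin{equation}\label{eq:riccati}
\frac{v(r)}r=\int_0^1t^{d-1}\,(Q+v^2)(rt)\,dt\ge\frac\Lambda d.
\end{equation}
It follows that $\ph$ decreases, that $Q$ is nondecreasing, and that $v'(0)\ge\Lambda/d$.

Let $[0,r_0)$ be the largest interval of this form in $[0,R)$ on which $v'>0$. On it, $Q+v^2$ is nondecreasing. By \eqref{eq:riccati}, so is $v(r)/r$, and therefore $v'\ge v/r\ge\Lambda/d$ on $(0,r_0)$. Continuity of $v'$ now forces $r_0=R$. The eigenvalues of $-\nabla^2\log\ph$ are $v'$ in the radial direction and $v/r$ in the tangential directions, and both are at least $\Lambda/d$.
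\end{proof}

\section{Symmetric stable processes and the fractional Laplacian}

For $f(s)=s^{\alpha/2}$ with $0<\alpha<2$, the process $X_t$ is the isotropic $\alpha$-stable process, and $\nu(x)$ is a constant multiple of $|x|^{-d-\alpha}$.

\subsection{Weight check}

The representation \eqref{eq:f} holds with $b=0$ and
\[
m(t)=\frac{\alpha/2}{\Gamma(1-\alpha/2)}\,t^{-1-\alpha/2}.
\]
This density is CM, and $(\log m)''=(1+\alpha/2)t^{-2}>0$. Moreover $\Lambda=\lambda^{2/\alpha}$.

\subsection{Superharmonicity and concavity}

The Main Theorem and both criteria therefore apply, and give the following result.

\begin{theorem}\label{thm:frac}
Let $0<\alpha<2$, and let $\ph$ be the ground state of $(-\Delta)^{\alpha/2}$ on a nonempty bounded open set $D\subset\R^d$, with eigenvalue $\lambda$.
\begin{itemize}
\item[\textup{(i)}] We have $-\Delta\ph>\lambda^{2/\alpha}\ph>0$ in $D$.
\item[\textup{(ii)}] If $D$ is an interval, then $\ph$ is strictly concave on $D$.
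\item[\textup{(iii)}] If $D$ is a ball, then $\nabla^2\log\ph\le-d^{-1}\lambda^{2/\alpha}\,\mathrm{Id}$ in $D$.
\end{itemize}
\end{theorem}

\begin{remark}
Part (ii) is the conjecture of \cite{BKM}. Part (i) compares with the earlier superharmonicity results as follows.
\begin{center}
\begin{tabular}{lll}
\hline
Reference & Exponent & Set\\
\hline
\cite{BK} & $\alpha=1$ & bounded Lipschitz domains\\
\cite{BKM} & $0<\alpha<2$ & middle half of an interval or box\\
\cite{BD} & $2/\alpha$ an integer & bounded Lipschitz domains\\
\cite{AJ} & $1<\alpha<2$ & balls, $d\le11$\\
Theorem~\ref{thm:frac} & $0<\alpha<2$ & all bounded open sets\\
\hline
\end{tabular}
\end{center}
\end{remark}

\section{Long convex domains and the Brascamp--Lieb property}

This section proves Theorem~\ref{thm:counter}. Two known phenomena guide the argument. On a long convex domain, the ground state of the Laplacian concentrates near the widest section and follows a one-dimensional Schr\"odinger equation; see Grieser and Jerison \cite{GJ}. On the other hand, ground states of fractional Schr\"odinger operators have polynomial tails created by single long jumps \cite{CMS,KK}. We show that the combination of these two effects is incompatible with concavity.

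We write $z=(x,y)\in\R\times\R^{d-1}$, $q=d+\alpha$ and $w(x)=1-|x|/L$, so that $D_L=\{|y|<w(x)\}$. Let $\ph$ and $\lambda$ be the ground state and eigenvalue of $D_L$. The parameter $L$ is always large. The letters $c,C$ denote positive constants depending only on $d$ and $\alpha$, and further dependence is shown by a subscript. Since $D_L$ contains a ball of radius $1/2$, we have $\lambda\le C$.

Let $\cE'$ be the form of $(-\Delta)^{\alpha/2}$ on $\R^{d-1}$. Let $\Phi$ and $\lambda_0$ be the ground state and eigenvalue of the unit ball of $\R^{d-1}$. The function $\Phi$ is bounded by \eqref{eq:killed}, and $\Phi\ge c$ on $\{|y|\le1/2\}$ by Theorem~\ref{thm:frac}. The ball of radius $\rho$ has ground state $\Phi_\rho(y)=\Phi(y/\rho)$ and eigenvalue $\lambda_0\rho^{-\alpha}$. Writing $\xi=(\xi_1,\xi')$, we have $|\xi|^\alpha\ge|\xi'|^\alpha$. Plancherel's theorem therefore gives
\begin{equation}\label{eq:sections}
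\lambda\int\ph^2\ge\int\cE'\bigl(\ph(x,\cdot),\ph(x,\cdot)\bigr)\,dx\ge\lambda_0\int_{D_L}w(x)^{-\alpha}\ph^2\ge\lambda_0\int\Bigl(1+\frac{\alpha|x|}L\Bigr)\ph^2.
\end{equation}
In particular, $\lambda\ge\lambda_0$.

\subsection{Local estimates}

Put
\[
\delta(z)=\operatorname{dist}(z,\R^d\setminus D_L),\qquad T(z)=\int\frac{\ph(z')}{(1+|z-z'|)^{q}}\,dz'.
\]
Note that $T(z')\le CT(z)$ whenever $|z-z'|\le2$.

\begin{lemma}\label{lem:local}
The following estimates hold for $z\in D_L$, uniformly in $L$.
\begin{itemize}
\item[\textup{(i)}] $\ph(z)\le CT(z)$.
\item[\textup{(ii)}] If $0<r\le1$ and $\delta(z)>r$, then $\ph(z)\ge c_rT(z)$.
\item[\textup{(iii)}] For every $\gamma>0$ there is $r>0$ such that $\ph(z)\le\gamma T(z)$ whenever $\delta(z)<r$.
\end{itemize}
\end{lemma}

\begin{proof}
By continuity it suffices to prove the estimates almost everywhere. The transition density satisfies $p_t(z)\le C\min(t^{-d/\alpha},t|z|^{-q})$ \cite{BG}. Thus (i) follows from \eqref{eq:killed} with $t=1$.

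For (ii), let $B$ be the ball with center $z$ and radius $r$. Let $\eta\in C_c^\infty(B)$ be a translate of a nonzero nonnegative bump function depending only on $r$. On $B$ we have $(-\Delta)^{\alpha/2}\eta\le C_r$. For $z'\notin B$,
\[
(-\Delta)^{\alpha/2}\eta(z')=-\nu*\eta(z')\le-c_r(1+|z-z'|)^{-q}.
\]
By \eqref{eq:weak}, $\int\ph\,(-\Delta)^{\alpha/2}\eta\ge0$, and hence $T(z)\le C_r\int_B\ph$. Since $\ph$ is superharmonic, $\int_B\ph\le|B|\,\ph(z)$.

For (iii), let $t\le1$ and split the expectation in \eqref{eq:killed} according to whether $|X_t-z|\le1$. By (i) and the bound on $p_t$,
\[
\ph(z)\le CT(z)\bigl(\mathbb P_z(\tau>t)+t\bigr).
\]
If $\delta(z)<r$, a supporting half-space of $D_L$ gives $\mathbb P_z(\tau>t)\le\mathbb P_0(\sup_{u\le t}X^{(1)}_u\le r)$, where $X^{(1)}$ is the first coordinate. This tends to $0$ with $r$, because the supremum is almost surely positive by symmetry and Blumenthal's zero--one law. Choose first $t$ and then $r$ small.
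\end{proof}

Let $A(x)=\ph(x,0)$, with $A(x)=0$ for $|x|\ge L$. In $D_L$ we have
\[
\tfrac12\bigl(w(x)-|y|\bigr)<\delta(x,y)\le w(x)-|y|.
\]
For $|x|\le L/2$ and $|y|\le1$, Lemma~\ref{lem:local} thus shows that $T(x,y)$ is comparable to $A(x)$. Consequently, for $|x|,|x'|\le L/2$ and $0<\sigma<1$,
\begin{equation}\label{eq:H1}
\ph(x,y)\ge c_\sigma A(x)\ \text{ if }|y|\le(1-\sigma)w(x),\qquad A(x')\ge cA(x)\ \text{ if }|x-x'|\le2.
\end{equation}
Also, for every $\gamma>0$ there is $\sigma\in(0,1)$, independent of $L$, such that
\begin{equation}\label{eq:H2}
\ph(x,y)\le\gamma A(x)\qquad\text{if }|x|\le L/2\text{ and }|y|\ge(1-\sigma)w(x).
\end{equation}
Finally, for $|x|\le L/2$ and $1/2\le\rho\le1$,
\begin{equation}\label{eq:H3}
cA(x)\le\int\ph(x,y)\Phi_\rho(y)\,dy\le C\int\ph(x,y)\,dy\le CA(x).
\end{equation}

\subsection{Failure of log-concavity}

\begin{proof}[Proof of Theorem~\ref{thm:counter}\textup{(i)}]
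Normalize $\|\ph\|_2=1$. Use the trial function
\[
\mathbf 1_{[0,\sqrt L]}(x)\,\sin(\pi x/\sqrt L)\,\Phi_\rho(y),\qquad\rho=1-2/\sqrt L,
\]
which has compact support in $D_L$. Since $|\xi|^\alpha\le|\xi_1|^\alpha+|\xi'|^\alpha$, we obtain
\[
\lambda\le\lambda_0\rho^{-\alpha}+CL^{-\alpha/2}\le\lambda_0+CL^{-\beta},\qquad\beta=\tfrac12\min(1,\alpha).
\]
By \eqref{eq:sections}, $\int|x|\ph^2\le CL^{1-\beta}$. Put $S(t)=2\int_{\{x>t\}}\ph^2$. Then $S(0)=1$, and Markov's inequality gives $S(t_0)\le1/2$ for some $0<t_0\le CL^{1-\beta}$.

Suppose that $\ph$ is log-concave. Marginals of log-concave functions are log-concave \cite{Pre}, so $S$ is log-concave. For large $L$ it follows that
\[
S(L/4)\le2^{-L/(4t_0)}\le\exp(-cL^\beta).
\]
On the other hand, Lemma~\ref{lem:local}(i) gives $1\le\|\ph\|_\infty\|\ph\|_1\le C\|\ph\|_1^2$. Hence $T\ge cL^{-q}$ on $D_L$. By Lemma~\ref{lem:local}(ii), $\ph\ge cL^{-q}$ on the ball with center $(L/3,0)$ and radius $1/10$. Thus $S(L/4)\ge cL^{-2q}$, a contradiction for large $L$.
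\end{proof}

\subsection{Nonconvex superlevel sets}

Assume now that $q>3$. For $1/2\le\rho\le1$, $h\in\R\setminus\{0\}$ and $|y|\le1$, put
\[
k(h,y)=\int\nu(h,y')\,\Phi_\rho(y+y')\,dy'.
\]
This kernel is even in $h$, and
\begin{equation}\label{eq:k}
k(h,y)\le\bar k(h):=C\min(|h|^{-1-\alpha},|h|^{-q}),\qquad k(h,y)\ge c|h|^{-q}\ \text{ for }|h|\ge1.
\end{equation}
The assumption $q>3$ gives $\int h^2\bar k(h)\,dh<\infty$.

Let $\theta\ge0$ be a compactly supported Lipschitz function on $\R$ whose derivative has finite total variation $V$. Define
\[
\Delta_h\theta(x)=\theta(x+h)+\theta(x-h)-2\theta(x),\qquad K\theta(x,y)=\frac12\int\Delta_h\theta(x)\,k(h,y)\,dh.
\]
Since $\int|\Delta_h\theta|\,dx\le Vh^2$, we have
\begin{equation}\label{eq:KL1}
\int\sup_{|y|\le1}|K\theta(x,y)|\,dx\le\iint|\Delta_h\theta(x)|\,\bar k(h)\,dh\,dx\le CV.
\end{equation}

\begin{lemma}\label{lem:test}
Let $I=\int\ph(x,y)\,\theta(x)\,\Phi_\rho(y)\,dx\,dy$.
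\begin{itemize}
\item[\textup{(i)}] If $w<\rho$ wherever $\theta>0$, then $(\lambda_0\rho^{-\alpha}-\lambda)I\le\int\ph\,K\theta$.
\item[\textup{(ii)}] If $w>\rho$ on $\operatorname{supp}\theta$, then $(\lambda_0\rho^{-\alpha}-\lambda)I\ge\int\ph\,K\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $u=\theta\Phi_\rho$ is nonnegative and belongs to $H$. We claim that
\begin{equation}\label{eq:commutator}
\cE(\ph,u)=\int\theta(x)\,\cE'\bigl(\ph(x,\cdot),\Phi_\rho\bigr)\,dx-\int\ph\,K\theta.
\end{equation}
Indeed,
\[
u(x,y)-u(x+h,y+y')=\theta(x)\bigl(\Phi_\rho(y)-\Phi_\rho(y+y')\bigr)+\bigl(\theta(x)-\theta(x+h)\bigr)\Phi_\rho(y+y').
\]
Multiply by $\ph(x,y)\,\nu(h,y')\mathbf 1_{\{|(h,y')|>1/j\}}$, integrate and symmetrize. Since $\int\nu(h,y')\,dh$ is the jump kernel of $\cE'$, this gives \eqref{eq:commutator} with truncated kernels. Now let $j\to\infty$. Dominated convergence applies to the two energy terms by the Cauchy--Schwarz inequality and \eqref{eq:sections}, and to the last term by \eqref{eq:KL1}.

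In case (i), for almost every $x$ with $\theta(x)>0$, the section $\ph(x,\cdot)$ has finite energy and compact support in $\{|y|<\rho\}$. By \eqref{eq:weak} for $\Phi_\rho$, the first integral in \eqref{eq:commutator} equals $\lambda_0\rho^{-\alpha}I$. By \eqref{eq:sub}, $\cE(\ph,u)\le\lambda I$.

In case (ii), $u$ has compact support in $D_L$, so $\cE(\ph,u)=\lambda I$. By \eqref{eq:sub} for $\Phi_\rho$, the first integral in \eqref{eq:commutator} is at most $\lambda_0\rho^{-\alpha}I$.
\end{proof}

Normalize $A(0)=1$, and put
\[
\ell=L^{1/3},\qquad\eps=\ell^{3-q},\qquad a(s)=A(s\ell).
\]
Note that $\eps\to0$ as $L\to\infty$. The next lemma shows that $a$ falls steeply until it meets a slowly varying tail.

\begin{lemma}\label{lem:profile}
There are positive constants $c_1,C_1$ and an integer $n_0\ge3$, depending only on $d$ and $\alpha$, such that the following hold whenever $L$ is large and $\ph$ is quasi-concave.
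\begin{itemize}
\item[\textup{(i)}] $a(R)\ge c_R>0$ for $0\le R\le2\ell$.
\item[\textup{(ii)}] $a(s)\ge c_1\eps s^{-q-1}$ for $1\le s\le2\ell$.
\item[\textup{(iii)}] $a(n)\le C_1n^{-1}a(n-2)+C_1\eps n^{-q-1}$ for all integers $n_0\le n\le\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
By quasi-concavity and symmetry, $\ph(x,y)\le A(x)$, and $A$ is even and nonincreasing on $[0,\infty)$. For $0\le s\le2\ell$ let $U=[s\ell,(s+1)\ell]$, which lies in $[0,L/2]$, and let
\[
\theta(x)=\mathbf 1_U(x)\,\sin\bigl(\pi(x/\ell-s)\bigr).
\]
Here $V=4\pi/\ell$. For all $x$ and $h$ we have $\Delta_h\theta(x)\ge-(\pi h/\ell)^2\theta(x)$. This is clear if $x\notin U$ or $|h|>\ell$. In the remaining case $\theta$ dominates the untruncated sine at $x\pm h$, so that $\Delta_h\theta(x)\ge2(\cos(\pi h/\ell)-1)\theta(x)$. Consequently, almost everywhere,
\begin{equation}\label{eq:Ktheta}
K\theta\ge-C\ell^{-2}\theta,\qquad K\theta(x,y)=\int\theta(x')\,k(x'-x,y)\,dx'\ge0\quad\text{for }x\notin U.
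\end{equation}

\emph{Lower bounds.} Take $\rho=w((s+2)\ell)=1-(s+2)\ell^{-2}$. By \eqref{eq:H3}, $\int\ph\theta\le CI$. Lemma~\ref{lem:test}(ii) and \eqref{eq:Ktheta} therefore give
\begin{equation}\label{eq:out}
0\le\int_{\{x\notin U\}}\ph\,K\theta\le\bigl(\lambda_0\rho^{-\alpha}-\lambda+C\ell^{-2}\bigr)I.
\end{equation}
For $s=0$ this shows that
\begin{equation}\label{eq:lambda}
\lambda\le\lambda_0+C\ell^{-2}.
\end{equation}
For general $s$, we use $\lambda\ge\lambda_0$ and \eqref{eq:H3} in \eqref{eq:out} to obtain
\begin{equation}\label{eq:out2}
\int_{\{x\notin U\}}\ph\,K\theta\le\frac{C(s+2)}\ell\int_s^{s+1}a.
\end{equation}

By \eqref{eq:k} and \eqref{eq:Ktheta}, $K\theta\ge c/\ell$ for $s\ell-2\le x\le s\ell-1$. Keep only this slab on the left of \eqref{eq:out2}. With \eqref{eq:H1} and \eqref{eq:H3}, we find a constant $C_0\ge1$ such that
\[
a(s)\le C_0(s+2)\int_s^{s+1}a.
\]
Let $\beta=1/(2C_0(R+2))$. For $s\le R$, monotonicity bounds the right-hand side by $(\beta a(s)+a(s+\beta))/(2\beta)$. Hence $a(s+\beta)\ge\beta a(s)$, and $a(R)\ge\beta^{\lceil R/\beta\rceil}$. This proves (i).

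Next, $K\theta\ge c\ell\,((s+2)\ell)^{-q}$ for $-\ell\le x\le-1$. On this range $A\ge a(1)\ge c$ by (i). Keeping only this slab in \eqref{eq:out2} gives
\[
c\,\ell^{2-q}(s+2)^{-q}\le C(s+2)\,\ell^{-1}a(s),
\]
which proves (ii).

\emph{Upper bound.} Take $s=n-1$ and $\rho=w(s\ell)=1-(n-1)\ell^{-2}$. By \eqref{eq:lambda}, if $n_0$ is large enough and $n\ge n_0$, then
\[
\lambda_0\rho^{-\alpha}-\lambda\ge\bigl(\lambda_0\alpha(n-1)-C\bigr)\ell^{-2}\ge cn\ell^{-2}.
\]
Also $I\ge c\ell\,a(n)$ by \eqref{eq:H3}.

We split $\int\ph\,K\theta$ into slabs. By \eqref{eq:KL1}, the region $|x|\ge(n-2)\ell$ contributes at most $Ca(n-2)/\ell$. For $0\le j\le n-3$, the set $j\ell\le|x|\le(j+1)\ell$ lies at distance at least $(n-2-j)\ell$ from $U$. By \eqref{eq:k} and \eqref{eq:Ktheta}, it contributes at most $C\ell^{2-q}a(j)(n-2-j)^{-q}$. Lemma~\ref{lem:test}(i) now yields
\begin{equation}\label{eq:recursion}
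n\,a(n)\le Ca(n-2)+C\eps\sum_{j=0}^{n-3}\frac{a(j)}{(n-2-j)^q},\qquad n_0\le n\le\ell.
\end{equation}

Suppose that $a(j)\le B(j+1)^{-q}$ for all $j<n$. Splitting the sum at $j=n/2$ bounds it by $CBn^{-q}$. Since $\eps\le1$, \eqref{eq:recursion} gives $a(n)\le CBn^{-q-1}$. This is at most $B(n+1)^{-q}$ once $n\ge n_1$, where $n_1\ge n_0$ does not depend on $B$ or $L$. As $a\le1$, induction with $B=(n_1+1)^q$ proves that $a(j)\le B(j+1)^{-q}$ for all $j\le\ell$. The sum in \eqref{eq:recursion} is thus at most $Cn^{-q}$, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}\textup{(ii)}]
Suppose that $\ph$ is quasi-concave along a sequence $L\to\infty$. Let $N$ be the least integer $n\ge n_0$ such that $a(n)\le2C_1\eps n^{-q-1}$. By Lemma~\ref{lem:profile}(iii),
\begin{equation}\label{eq:drop}
a(n)\le\frac{2C_1}n\,a(n-2)\qquad\text{if }n_0\le n<N\text{ and }n\le\ell.
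\end{equation}
If $N>\ell$, then iterating \eqref{eq:drop} gives $a(\lfloor\ell\rfloor)\le C2^{-\ell}$. This contradicts Lemma~\ref{lem:profile}(ii) for large $L$, so $N\le\ell$. Moreover $N\to\infty$, by Lemma~\ref{lem:profile}(i) and $\eps\to0$.

Put $x_0=(N-3)\ell$, $x_1=N\ell$ and $x_2=2N\ell$. Monotonicity and \eqref{eq:drop} with $n=N-1$ give the first of the following inequalities. Lemma~\ref{lem:profile}(ii) and the definition of $N$ give the second:
\begin{equation}\label{eq:three}
A(x_0)\ge cN\,A(x_1),\qquad A(x_2)\ge c_2\,A(x_1).
\end{equation}
Here $c_2>0$ does not depend on $L$. Choose $\sigma$ so that \eqref{eq:H2} holds with $\gamma=c_2/2$, and choose $y_0$ with $|y_0|=(1-\sigma/2)w(x_0)$. By \eqref{eq:H1} and \eqref{eq:three}, for large $L$,
\[
\ph(x_0,y_0)\ge c_{\sigma/2}\,cN\,A(x_1)\ge A(x_1)\ge A(x_2)=\ph(x_2,0).
\]
With $t=3/(N+3)$, the point $z_1=(x_1,(1-t)y_0)$ lies on the segment from $(x_0,y_0)$ to $(x_2,0)$. Quasi-concavity gives $\ph(z_1)\ge A(x_2)\ge c_2A(x_1)$.

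However, $t\le\sigma/2$ for large $L$, so $|(1-t)y_0|\ge(1-\sigma)w(x_1)$. By \eqref{eq:H2}, $\ph(z_1)\le\frac12c_2A(x_1)$. Since $A(x_1)>0$, this is a contradiction.
\end{proof}

\section{Other operators and limits of the method}

\subsection{Relativistic, mixed and logarithmic operators}

Let $0<\alpha<2$ and $M>0$. The unbounded Bernstein functions
\[
(s+M)^{\alpha/2}-M^{\alpha/2},\qquad s+s^{\alpha/2},\qquad\log(1+s)
\]
have L\'evy densities proportional to $e^{-Mt}t^{-1-\alpha/2}$, $t^{-1-\alpha/2}$ and $e^{-t}/t$, respectively. All three densities are CM and log-convex. The corresponding ground states are therefore superharmonic on every bounded open set, concave on intervals and log-concave on balls.

\subsection{Densities that are not completely monotone}

For $0<\alpha<\alpha'<2$, the density $m(t)=\max(t^{-1-\alpha/2},t^{-1-\alpha'/2})$ is log-convex. It is not differentiable at $t=1$, so it is not CM, and the theory of complete Bernstein functions does not apply to it. The Main Theorem and Criterion~\ref{crit:conc} still hold, because Lemma~\ref{lem:kaluza} requires only log-convexity.

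\subsection{What remains open}

The identity \eqref{eq:identity} controls only the trace of the Hessian of $\ph$. This determines the shape of $\ph$ on intervals and balls, and Theorem~\ref{thm:counter} shows that those conclusions do not extend to all convex domains. For $d=2$ and $\alpha\le1$ we have disproved log-concavity but not quasi-concavity, since the kernel $k$ then has no second moment. We also do not know whether Criterion~\ref{crit:ball} holds for every log-convex $m$.

\end{document}
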